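\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\Div}{\operatorname{Div}}

\title[Massless electron limit with Landau collisions]{On the massless electron limit for a magnetized Vlasov--Poisson--Landau system with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a three-dimensional plasma in a bounded external magnetic field. Ions are collisionless. Electrons collide with a heavy neutral gas, and with each other through the Landau--Coulomb operator. For data of arbitrary size with finite energy and entropy, we prove that renormalized solutions converge, along a subsequence and globally in time, as the mass ratio tends to zero. The electron distribution converges strongly to a local Maxwellian. Its density and its nonconstant temperature solve the entropy formulation of an anisotropic energy-transport system, coupled with the Vlasov equation for the ions. If the electron-neutral collision frequency grows at least quadratically, the limit agrees with the classical solution for as long as the latter exists. No bound on the density or the temperature is assumed. The main difficulty is the singular entropy flux, which we control by applying compensated integrability on the fast time scale of the electrons.

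\smallskip
\noindent\textsc{Keywords.} Massless electrons; Landau equation; magnetic field; renormalized solutions; energy-transport model; compensated integrability.

\smallskip
\noindent\textsc{AMS subject classifications.} 35Q83, 35Q84, 35B25, 82D10, 76X05
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Electrons are so much lighter than ions that plasma models usually describe them as a fluid. Herda \cite{H} justified such a reduction for a magnetized two-species plasma, for large data and all times. In his model, electron collisions are represented by a linear Fokker--Planck operator. This operator imposes its own temperature, and the limit is an isothermal drift-diffusion equation.

Actual collisions behave differently. Those between electrons conserve energy, and those with heavy particles nearly do. The electron temperature is therefore an unknown of the limit, with its own transport law. The resulting equations have been known formally since Braginskii \cite{Br} and Degond and Lucquin-Desreux \cite{DLu}; see the review \cite{D07}. In this paper we derive a system of this kind from the nonlinear Landau equation, in the scaling of \cite{H}, again for large data and all times.

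\subsection{The physical model}

The plasma consists of ions of mass $m_i$ and electrons of mass $m_e$, with opposite charges. They move in their own electrostatic field and in a given magnetic field. As in \cite{H}, collisions involving ions are neglected. Coulomb collisions between electrons are described by the Landau operator
\[
Q(f)=\nabla_v\cdot\int_{\R^3}a(v-v_*)\big(f_*\nabla_v f-f\nabla_{v_*}f_*\big)\,dv_*,\qquad a(z)=\frac{|z|^2I_3-z\otimes z}{|z|^3},
\]
where $f_*=f(v_*)$. Electrons also collide, with frequency $\nu(|v|)$, with a uniform gas of heavy neutral atoms at rest, whose temperature we take as unit. To leading order these collisions only change the direction of the velocity. Energy is exchanged at a rate smaller by the mass ratio \cite{D07}. We model the two effects by the Lorentz operator and a Fokker--Planck operator,
\[
Lf=\nu\,([f]-f),\qquad \mathcal Ff=\nabla_v\cdot\big(\nu(\nabla_vf+vf)\big),
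\]
where $[f](v)$ is the average of $f$ over the sphere of radius $|v|$.

\subsection{Scaling}

We use the scaling of \cite[Section 1.2]{H}. Let $\e=\sqrt{m_e/m_i}\in(0,1]$. Each velocity is measured in units of the thermal speed of its species, and time in units of the ion transit time. Electron transport then has rate $\e^{-1}$, while electron gyration and collisions have rate $\e^{-2}$. Atoms and ions have comparable masses, so the energy exchange $\mathcal F$ has rate one. The other parameters are set to one.

\subsection{The mathematical model}

For $x\in\T^3=\R^3/\mathbb Z^3$ and $v\in\R^3$, the system is
\begin{equation}\label{sys}
\left\{
\begin{aligned}
&\partial_tf_i^\e+v\cdot\nabla_xf_i^\e+(-\nabla_x\phi^\e+v\wedge B)\cdot\nabla_vf_i^\e=0,\\
&\e\partial_tf_e^\e+v\cdot\nabla_xf_e^\e+\Big(\nabla_x\phi^\e-\frac{v\wedge B}{\e}\Big)\cdot\nabla_vf_e^\e=\frac1\e\big(Q(f_e^\e)+Lf_e^\e\big)+\e\mathcal Ff_e^\e,\\
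&\phi^\e=G*(n_i^\e-n_e^\e).
\end{aligned}\right.
\end{equation}
Here $G$ is the mean-zero Green function of $-\Delta$. The densities and currents are $n_s^\e=\int f_s^\e dv$ for $s\in\{i,e\}$, $j_i^\e=\int vf_i^\e dv$ and $j_e^\e=\e^{-1}\int vf_e^\e dv$. The total energy is
\[
E^\e=\frac12\iint|v|^2(f_i^\e+f_e^\e)\,dv\,dx+\frac12\int|\nabla_x\phi^\e|^2dx .
\]
With $\jv=(1+|v|^2)^{1/2}$, we make the following assumptions.
\begin{itemize}
\item[(A1)] $B\in L^\infty((0,\infty)\times\T^3)$. The function $\nu$ is smooth and radial, and for some $\kappa>0$ it satisfies $\nu\ge c\jv^\kappa$ and $|\nabla^l\nu|\le C_l\jv^{\kappa-l}$ for all $l\ge0$.
\item[(A2)] $f_i^\ini,f_e^\ini\ge0$ have mass one, $f_i^\ini\in L^\infty$, $f_e^\ini\ln f_e^\ini\in L^1$, and the initial energy $E^\ini$ is finite.
\end{itemize}
Hard-sphere atoms correspond to $\kappa=1$.

\emph{From now on, a quantity without a species index refers to electrons.} For a function $f=g^2$ of $v$, with $g\ge0$, set
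\begin{gather*}
H(f)=\int(f\ln f-f)\,dv,\qquad I(f)=4\int\nu|\nabla_vg|^2dv,\qquad m(f)=\int\jv^{2+\kappa}f\,dv,\\
w(g)=\sqrt{a(v-v_*)}\,(\nabla_v-\nabla_{v_*})(gg_*),\\
\mathcal D(f)=2\iint|w(g)|^2dv\,dv_*+\frac1{8\pi}\int_{\R^3}\int_{\mathbb S^2}\nu\,\big(f(v)-f(|v|e)\big)\ln\frac{f(v)}{f(|v|e)}\,de\,dv .
\end{gather*}
The functional $\mathcal D$ is the entropy dissipation of $Q+L$. We write $\omega=\nabla_v\cdot(\nu v)$, $g^\e=\sqrt{f^\e}$, $H^\e=H(f^\e)$ and
\begin{gather*}
\sigma^\e=\frac{\mathcal D(f^\e)}{\e^2},\qquad J^\e=\frac1\e\int v(f^\e\ln f^\e-f^\e)\,dv,\\
r^\e=\frac{g^\e-[g^\e]}\e,\qquad q^\e=\frac{w(g^\e)}\e,\qquad K^\e=\int\sqrt a\,g^\e_*\,q^\e\,dv_* .
\end{gather*}
Thus $Q(f^\e)=2\e\nabla_v\cdot(g^\e K^\e)$. Since $(s-s')\ln(s/s')\ge4(\sqrt s-\sqrt{s'})^2$,
\begin{equation}\label{sig}
\sigma^\e\ge2\iint|q^\e|^2dv\,dv_*+4\int\nu|r^\e|^2dv .
\end{equation}

We call $\beta\in C^\infty([0,\infty))$ \emph{admissible} if $\beta(0)=0$ and $\beta'$ has compact support. We put $\Theta(s)=-4s^2\beta''(s^2)$ and, omitting the superscript $\e$, we understand
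\begin{equation}\label{renQ}
\begin{aligned}
\e^{-1}\beta'(f)Q(f)&=2\nabla_v\cdot(g\beta'(f)K)+\Theta(g)\nabla_vg\cdot K,\\
\beta'(f)\mathcal Ff&=\nabla_v\cdot(\nu\nabla_v\beta(f))+\nu v\cdot\nabla_v\beta(f)+\omega f\beta'(f)+\nu\Theta(g)|\nabla_vg|^2 .
\end{aligned}
\end{equation}
These expressions make sense under the bounds below, by Lemma \ref{landau}. As usual for the Landau equation \cite{V,AV}, solutions are renormalized and carry a defect measure.

\begin{defi}\label{D1}
A family $(f_i^\e,f^\e)_\e$ of nonnegative functions is a \emph{family of physical solutions} of \eqref{sys} if the following holds for every $T>0$, with constants independent of $\e$.
\begin{enumerate}
\item[\textbf{1)}] $\|f_i^\e(t)\|_{L^p}\le\|f_i^\ini\|_{L^p}$ for $1\le p\le\infty$, and
\begin{equation}\label{U}
\operatorname*{ess\,sup}_{t<T}\Big(E^\e+\iint f^\e|\ln f^\e|\Big)+\int_0^T\!\!\int\Big(\sigma^\e+I(f^\e)+m(f^\e)+(n_i^\e)^2+(n^\e)^{8/7}\Big)\le C_T .
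\end{equation}
\item[\textbf{2)}] The ion equation and $\partial_tn^\e+\nabla_x\cdot j^\e=0$ hold in distributions, with their initial data.
\item[\textbf{3)}] For every admissible $\beta$, in distributions and with initial datum $\beta(f^\ini)$,
\begin{multline}\label{ren}
\e\partial_t\beta(f^\e)+v\cdot\nabla_x\beta(f^\e)+\Big(\nabla_x\phi^\e-\frac{v\wedge B}\e\Big)\cdot\nabla_v\beta(f^\e)\\
=\beta'(f^\e)\Big(\frac{Q(f^\e)+Lf^\e}\e+\e\mathcal Ff^\e\Big)+\mathfrak m^\e_\beta .
\end{multline}
The measure $\mathfrak m_\beta^\e$ is nonnegative if $\beta$ is concave. Its total variation on $\{t\le T,\ |v|\le R\}$ is at most $C_{\beta,T,R}\,\e$.
\item[\textbf{4)}] For almost every $t$, $\ E^\e(t)\le E^\ini+\int_0^t\iint(\omega-\nu|v|^2)f^\e$.
\item[\textbf{5)}] In distributions and with initial datum $H(f^\ini)$,
\[
\partial_tH^\e+\nabla_x\cdot J^\e+\sigma^\e+I(f^\e)\le\int\omega f^\e dv .
\]
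\end{enumerate}
\end{defi}

We shall construct such a family for all data satisfying (A2). Any family of smooth, rapidly decaying solutions is also physical, by Section \ref{S2}.

\subsection{Main results}

For $n,\theta>0$ define
\[
M_{n,\theta}=\frac{n\,e^{-|v|^2/2\theta}}{(2\pi\theta)^{3/2}},\qquad\alpha=\ln\frac n{(2\pi\theta)^{3/2}},\qquad W=n\lambda(\theta)(1-\theta),
\]
where $\lambda(\theta)=\theta^{-1}\int\nu|v|^2M_{1,\theta}\,dv$ is comparable to $1+\theta^{\kappa/2}$. With $g=\sqrt{M_{n,\theta}}$, let
\begin{gather*}
\Lambda h=\sqrt a\,(\nabla_v-\nabla_{v_*})(gh_*+hg_*),\\
\mathcal B(h,\tilde h)=\int\nu h\tilde h+\frac12\iint\Lambda h\cdot\Lambda\tilde h+\int h\,(v\wedge B)\cdot\nabla_v\tilde h .
\end{gather*}
Let $V$ be the space of functions $h=v\cdot k(|v|)$ in $L^2(\nu\,dv)$ such that $\Lambda h\in L^2$. For $X=(X_0,X_1)\in\R^3\times\R^3$, Lemma \ref{cell} provides a unique $h_X\in V$ with
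\begin{equation}\label{cellp}
\mathcal B(h_X,\tilde h)=-\int g\,v\cdot\big(X_0+\tfrac12|v|^2X_1\big)\tilde h\,dv\qquad\text{for all }\tilde h\in V .
\end{equation}
The $6\times6$ transport matrix $\mathbb D=\mathbb D(n,\theta,B)$ is defined by $\mathbb DX=-\int(v,\frac12|v|^2v)\,gh_X\,dv$. It satisfies $X\cdot\mathbb DX=\mathcal B(h_X,h_X)$, and it is in general not symmetric. The limit system is
\begin{equation}\label{ET}
\left\{
\begin{aligned}
&\partial_tf_i+v\cdot\nabla_xf_i+(-\nabla_x\phi+v\wedge B)\cdot\nabla_vf_i=0,\qquad\phi=G*(n_i-n),\\
&\partial_tn+\nabla_x\cdot j=0,\\
&\partial_t\big(\tfrac32n\theta\big)+\nabla_x\cdot j_E=j\cdot\nabla_x\phi+W,\\
&(j,j_E)=-\mathbb D(n,\theta,B)X,\qquad X=\big(\nabla_x\alpha-\theta^{-1}\nabla_x\phi,\ \theta^{-2}\nabla_x\theta\big).
\end{aligned}\right.
\end{equation}
Its entropy, entropy flux and entropy production are
\[
H=H(M_{n,\theta})=n\big(\alpha-\tfrac52\big),\qquad J=\alpha j-\theta^{-1}j_E,\qquad\sigma=X\cdot\mathbb DX .
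\]
For positive $C^1$ functions $n,\theta$ satisfying the continuity equation, the energy equation is equivalent to
\begin{equation}\label{enteq}
\partial_tH+\nabla_x\cdot J+\sigma+W/\theta=0 .
\end{equation}
We denote by $E$ the total energy of $(f_i,M_{n,\theta},\phi)$. Our notion of weak solution follows that of Feireisl and Novotn\'y \cite{FN} for heat-conducting fluids.

\begin{defi}\label{D2}
A triplet $(f_i,n,\theta)$, with $f_i,n\ge0$ and $\theta>0$, is a \emph{weak solution} of \eqref{ET} if the following holds on every interval $(0,T)$.
\begin{enumerate}
\item[\textbf{1)}] $\|f_i(t)\|_{L^p}\le\|f_i^\ini\|_{L^p}$ for all $p$, the quantities $E$ and $\|H\|_{L^1_x}$ are bounded, and $n_i^2+n^{8/7}+n\theta^{1+\kappa/2}+n/\theta\in L^1_{t,x}$.
\item[\textbf{2)}] $\Phi(n,\theta)\in L^1_tW^{1,1}_x$ for every $\Phi\in C_c^\infty((0,\infty)^2)$. By locality of weak derivatives, this defines $\nabla_xn$ and $\nabla_x\theta$ almost everywhere on $\{n>0\}$. The functions $j,J,\sigma$, given by the formulas above on $\{n>0\}$ and by $0$ elsewhere, belong to $L^1_{t,x}$.
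\item[\textbf{3)}] The first two lines of \eqref{ET} hold in distributions, with data $f_i^\ini$ and $\int f^\ini dv$.
\item[\textbf{4)}] $E(t)\le E^\ini+\int_0^t\int W$ for almost every $t$, and \eqref{enteq} holds with ``$\le$'' in distributions, with initial datum $H(f^\ini)$.
\end{enumerate}
\end{defi}

Suppose that such a solution is smooth and positive, and that $f^\ini=M_{n,\theta}|_{t=0}$. Multiplying the entropy inequality by $\theta$ and comparing with the energy inequality shows that both are equalities. The solution then satisfies all of \eqref{ET}.

\begin{theo}\label{T1}
Under \textup{(A1)} and \textup{(A2)}, there exists a family of physical solutions of \eqref{sys}. For any such family, every sequence $\e\to0$ has a subsequence along which, for all $T>0$,
\[
\begin{aligned}
f_e^\e&\to M_{n,\theta}&&\text{strongly in }L^1\big((0,T)\times\T^3\times\R^3;\jv^2dv\,dx\,dt\big),\\
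f_i^\e&\to f_i&&\text{weakly-$\star$ in }L^\infty,\\
\nabla_x\phi^\e&\to\nabla_x\phi&&\text{strongly in }L^p_{t,x}\text{ for }1\le p<2,\\
(j^\e,J^\e)&\to(j,J)&&\text{weakly in }L^1_{t,x},
\end{aligned}
\]
and $(f_i,n,\theta)$ is a global weak solution of \eqref{ET}.
\end{theo}

Our second result identifies the limit. A \emph{classical solution} on $[0,T]$ is a distributional solution $(\bar f_i,\bar n,\bar\theta)$ of \eqref{ET} with $0\le\bar f_i\in C_c^1([0,T]\times\T^3\times\R^3)$ and with $\bar n,\bar\theta$ positive and $C^1$ on $[0,T]\times\T^3$. Writing $M=M_{n,\theta}$ and $\bar M=M_{\bar n,\bar\theta}$, we set
\[
\mathcal E=\iint\bar\theta\Big(M\ln\frac M{\bar M}-M+\bar M\Big)+\iint\Big(\frac12|f_i-\bar f_i|^2+\chi f_i\Big)+\frac12\int|\nabla_x\phi-\nabla_x\bar\phi|^2 .
\]
The weight $0\le\chi\le|v|^2/2$, defined in Section \ref{S6}, vanishes on the support of $\bar f_i$. We denote by $\mathcal E^\ini$ the same expression at $t=0$, with $(f^\ini,f_i^\ini)$ in place of $(M,f_i)$.

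\begin{theo}\label{T2}
Consider a weak solution and a classical solution of \eqref{ET} on $[0,T]$. Assume that $\kappa\ge2$, or else that $\min(n,\theta)$ is bounded. If $\mathcal E^\ini\le1$, then
\[
\mathcal E(t)\le C(\mathcal E^\ini)^{c}\qquad\text{for almost every }t<T .
\]
The constants $C,c>0$ depend on the weak solution only through $\|n\|_{L^{8/7}_{t,x}}$ and, if $\kappa<2$, the bound on $\min(n,\theta)$.

In particular, if $\kappa\ge2$ and $(f_i^\ini,f_e^\ini)=(\bar f_i,\bar M)|_{t=0}$, every family of physical solutions converges to the classical solution on $[0,T]$, without extraction.
\end{theo}

\begin{rema}
The results have the following limitations. We do not obtain the local energy equation for rough solutions. If $f_e^\ini$ is not a centered local Maxwellian, the limit retains the kinetic initial entropy, and we do not describe the initial layer. For $\kappa<2$, Theorem \ref{T1} is unconditional but Theorem \ref{T2} is not. Finally, the proofs use the operator $\mathcal F$, although it is smaller than the other collision terms by a factor $\e^2$.
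\end{rema}

Isothermal diffusion limits with linear collisions were obtained by Poupaud and Soler \cite{PS}, Masmoudi and Tayeb \cite{MT}, El Ghani and Masmoudi \cite{EM}, and Herda \cite{H}. From these works we take the use of velocity averages and of fluctuations of $\sqrt f$. For semiconductors, the energy-transport model was derived by an asymptotic expansion in \cite{BDG}. Convergence was proved by G\'enieys \cite{G} for the linearized equation, and by Ben Abdallah, Desvillettes and G\'enieys \cite{BDeG} for Fermi--Dirac statistics under assumed uniform bounds on the solutions.

With weaker collisions, the massless limit leads instead to a spatially constant temperature. It was justified by Bardos, Golse, Nguyen and Sentis \cite{BGNS} under regularity assumptions, and by Flynn and Guo \cite{FG} for the Landau system with cross collisions, for short times and nearly Maxwellian electrons. For the bounds that non-isothermal limits usually require, see the recent paper \cite{A} on the BGK model. We know of no published derivation of a non-isothermal model, far from global equilibrium, from renormalized solutions of the Landau equation.

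The natural estimates do not control the energy flux, so the temperature has to be recovered from the entropy balance. They do not control $J^\e$ either: this flux carries a factor $\e^{-1}$ and requires more than an $L\ln L$ bound. Our main step, Proposition \ref{gain}, is a bound on $n^\e$ in $L^{8/7}$ that is uniform in $\e$. It comes from Serre's inequality \cite{S1,S2}, applied to the momentum balance on time intervals of length $\e$, and from the Cram\'er--Rao inequality. Two further observations are needed. First, the magnetic term vanishes on radial functions, so the Lorentz dissipation controls it. This supplies the control that \cite{H} left open for linear Boltzmann operators. Second, a parity argument linearizes the Landau operator around a Maxwellian that is neither smooth nor bounded below.

Section \ref{S2} contains the a priori estimates and Section \ref{S3} the construction of solutions. We prove compactness in Section \ref{S4}, complete the proof of Theorem \ref{T1} in Section \ref{S5}, and prove Theorem \ref{T2} in Section \ref{S6}.

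\section{A priori estimates}\label{S2}

We omit the superscript $\e$. Constants may depend on $T$, $\nu$, $\|B\|_\infty$ and the bounds in (A2), but not on $\e$. Up to Proposition \ref{gain}, we consider a smooth, rapidly decaying solution of \eqref{sys} on $[0,T+1]$.

\begin{lem}[Energy and entropy]\label{basic}
Properties 4) and 5) of Definition \ref{D1} hold with equality, and the $L^p$ norms of $f_i$ are conserved. All terms of \eqref{U} except possibly the last two are bounded, and so is $\|n_i\|_{L^\infty_tL^{5/3}_x}$.
\end{lem}

\begin{proof}
Multiply the equations by $|v|^2/2$ and $|v|^2/(2\e)$. The operators $Q$, $L$ and the magnetic terms do not contribute, and $\frac d{dt}\frac12\|\nabla_x\phi\|_2^2=\int\nabla_x\phi\cdot(j_i-j)$. This gives 4). Since $|\omega|\le\frac12\nu|v|^2+C$, both $E$ and $\iint m(f)$ are bounded.

Multiplying the electron equation by $\e^{-1}\ln f$ gives 5). We integrate it in $t,x$ and use $f|\ln f|\le f\ln f+|v|^2f+Ce^{-|v|^2/4}$. Finally, the ion flow preserves volume, and $n_i^{5/3}\le C\|f_i\|_\infty^{2/3}\int|v|^2f_i\,dv$.
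\end{proof}

\begin{lem}[Serre]\label{serre}
If $A$ is a field of symmetric nonnegative $4\times4$ matrices on $(0,1)\times\T^3$, then
\[
\int_0^1\!\!\int(\det A)^{1/3}\le C\big(\|A\|_{L^\infty_tL^1_x}+\|\Div_{t,x}A\|_{L^1_{t,x}}\big)^{4/3}.
\]
\end{lem}

\begin{proof}
For a compactly supported nonnegative symmetric tensor on $\R^4$, \cite[Theorem 2.3]{S1} gives $\int(\det A)^{1/3}\le C\|\Div A\|_{\mathcal M}^{4/3}$. By mollification and Fatou's lemma, this holds for integrable $A$. Extend $A$ periodically in $x$, and multiply it by a spatial cutoff and by $\mathbf 1_{(0,1)}(t)$.
\end{proof}

If a distribution $f$ has density $n>0$ and $f/n$ has covariance matrix $\Sigma$, then
\begin{equation}\label{det}
\det\int(1,v)\otimes(1,v)f\,dv=n^4\det\Sigma .
\end{equation}
The use of Serre's inequality to bound the density of a collisionless plasma, as in the next lemma, appears in Wang \cite{W}; see also \cite{CY} for the magnetized case.

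\begin{lem}[Ion density]\label{ions}
One has $\|n_i\|_{L^2_{t,x}}\le C$.
\end{lem}

\begin{proof}
By Chebyshev's inequality, half of the mass of $f_i(t,x,\cdot)$ lies in an ellipsoid of volume $C(\det\Sigma_i)^{1/2}$. As $f_i$ is bounded, $\det\Sigma_i\ge cn_i^2$. The ion tensor in \eqref{det} has divergence $(0,-n_i\nabla_x\phi+j_i\wedge B)$. On each unit time interval, Lemmas \ref{basic} and \ref{serre} therefore give $\|n_i\|_{L^2}^2\le C(1+\|n_i\|_{L^2})^{4/3}$.
\end{proof}

\begin{prop}[Electron density]\label{gain}
One has $\int_0^T\int n^{8/7}\le C$.
\end{prop}

\begin{proof}
Let $\tau=t/\e$ and $A_0=\int(1,v)\otimes(1,v)f\,dv$. Since $Q$ conserves momentum,
\[
\Div_{\tau,x}A_0=(0,\ n\nabla G*n_i-n\nabla G*n+F_0),\qquad F_0=-j\wedge B-\frac1\e\int\nu vf\,dv+\e\int(\nabla\nu-\nu v)f\,dv .
\]
We have $f-[g]^2=\e r(g+[g])$, and $[g]^2$ is even. By \eqref{sig} and the Cauchy--Schwarz inequality, $|j|+|F_0|\le C(\sigma+m(f))$.

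We next treat the electric terms. Let $d$ be the distance to the origin in $\T^3$. Lemma \ref{basic} bounds $\nabla G*n=\nabla G*n_i-\nabla_x\phi$ in $L^\infty_tL^2_x$. Hence
\begin{equation}\label{self}
\iint\frac{n(x)n(y)}{d(x-y)}\,dx\,dy\le C .
\end{equation}
Since $|\nabla G|\le Cd^{-2}$ and $d^{-2}*d^{-2}\le Cd^{-1}$, it follows that
\begin{equation}\label{cross}
\int n|\nabla G*n_i|\le C\|n_i\|_{L^2_x}\|d^{-2}*n\|_{L^2_x}\le C\|n_i\|_{L^2_x}.
\end{equation}

We have no $L^1$ bound on the self-force $n\nabla G*n$. Following \cite{S2}, we write it as the divergence of a nonnegative tensor. Split $G=U+G_0$, with $G_0$ smooth and $U\ge0$ radial, nonincreasing and supported in $|z|\le1/4$. Set
\[
S(x)=\frac12\int\frac{-U'(|z|)}{|z|}\,z\otimes z\int_0^1n(x+sz)\,n(x+(s-1)z)\,ds\,dz\ \ge0 .
\]
On the product of the two densities, $z\cdot\nabla_x$ acts as $\partial_s$. Therefore $\Div S=n\nabla U*n$. Moreover $\|S\|_{L^1_x}\le C$ by \eqref{self}.

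Add $S$ to the spatial block of $A_0$ and call the result $A$. Then $A\ge A_0$, $A$ is bounded in $L^\infty_\tau L^1_x$, and
\[
\|\Div_{\tau,x}A\|_{L^1_x}\le C\int(1+\sigma+m(f)+n_i^2)\,dx .
\]

To bound $\det A$ from below, let $u$ be the mean velocity and $e$ a unit vector. Integration by parts gives
\[
n=-\int((v-u)\cdot e)\,e\cdot\nabla_vf\,dv\le C(n\,e\cdot\Sigma e)^{1/2}I(f)^{1/2}.
\]
Every eigenvalue of $\Sigma$ is thus at least $cn/I(f)$. By \eqref{det},
\[
n^{7/6}\le C(\det A)^{1/6}I(f)^{1/2}.
\]

Let $O_l=\{l<\tau<l+1\}\times\T^3$ and $N_l=\int_{O_l}(1+\sigma+m(f)+I(f)+n_i^2)\,dx\,d\tau$. Lemma \ref{serre} yields $\int_{O_l}n^{7/6}\le CN_l^{2/3}N_l^{1/2}$. Interpolation with the mass makes the bound linear in $N_l$:
\[
\int_{O_l}n^{8/7}\le\Big(\int_{O_l}n^{7/6}\Big)^{6/7}\Big(\int_{O_l}n\Big)^{1/7}\le CN_l .
\]
Multiply by $\e$ and sum over $0\le l\le T/\e$. The sum $\e\sum N_l$ is bounded by Lemmas \ref{basic} and \ref{ions}.
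\end{proof}

This proves \eqref{U}. We record two facts that will be used with it. By the H\"older and Sobolev inequalities in $v$,
\begin{equation}\label{Lp}
\int f^{19/17}dv\le n^{16/17}\|f\|_{L^3_v}^{3/17}\le C\big(n^{8/7}+I(f)\big).
\end{equation}
Also, with $\kappa_1=\min(\kappa,1)$ and for all $s\ge0$,
\begin{equation}\label{dom}
\jv^{2-\kappa_1}s\,(1+\ln^2s)\le C\big(\jv^2s+s^{18/17}+\jv^{-4}\big).
\end{equation}
For $s\ge1$ this is Young's inequality. For $s<1$, distinguish whether or not $s\ge\exp(-\jv^{\kappa_1/2})$. If a sequence satisfying \eqref{U} converges in $L^1$, it converges in $L^{18/17}$ and in $L^1(\jv^p)$ for all $p<2+\kappa$. The right-hand side of \eqref{dom}, evaluated along the sequence, then converges in $L^1$.

The last lemma handles the quadratic term in \eqref{renQ}. It rests on an integration by parts used by Lions \cite{L} and Villani \cite{V}. Fix $\zeta\in C_c^\infty(\R^3)$ and $\vartheta\in C_c^\infty([0,\infty))$, and set
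\[
Y(g)=\zeta(v)\,\vartheta(g)\sqrt a\,g_*\nabla_vg .
\]

\begin{lem}\label{landau}
\textbf{(a)} If $0\le g\in H^1(\R^3)$, then $\|Y(g)\|_2^2\le C(\|w(g)\|_2^2+\|g\|_2^2)$.

\textbf{(b)} Suppose that $g_k\to g$ in $L^2_{t,x,v}$, with $\nabla_vg_k$ and $w(g_k)$ bounded in $L^2$. Then $w(g_k)\rightharpoonup w(g)$ and $Y(g_k)\rightharpoonup Y(g)$ in $L^2_{t,x,v,v_*}$, and
\[
\limsup\|Y(g_k)-Y(g)\|_2\le C\limsup\|w(g_k)\|_2 .
\]
\end{lem}

\begin{proof}
Let $b=\nabla\cdot a=-2z/|z|^3$, so that $\nabla\cdot b=-8\pi\delta_0$. We have $\sqrt a\,g_*\nabla_vg-w(g)=g\sqrt a\,\nabla_{v_*}g_*$. Take $\psi\in C_c^\infty(\R^3)$ and $\Xi\in C_c^\infty([0,\infty))$, and put $Z(s)=\int_0^su\,\Xi(u)\,du$. With $f=g^2$,
\begin{equation}\label{star}
\begin{aligned}
\iint\psi\,\Xi(g)\,\sqrt a\,g_*\nabla_vg\cdot\big(\sqrt a\,g_*\nabla_vg-w(g)\big)&=\frac12\int\psi\,\nabla_vZ(g)\cdot(b*f)\\
&=4\pi\int\psi Z(g)f-\frac12\int Z(g)\nabla\psi\cdot(b*f).
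\end{aligned}
\end{equation}
All integrals converge by Hardy's inequality. The function $Z$ is bounded, and so is $\int_{|v|\le R}|b(v-v_*)|dv$ as a function of $v_*$. The last line is therefore at most $C\|g\|_2^2$. The choice $\psi=\zeta^2$, $\Xi=\vartheta^2$ gives (a).

In (b), the weak limits are identified away from the diagonal $v=v_*$, as products of a strongly and a weakly convergent sequence. Write $Y_k,w_k,Y,w$ for short. The last line of \eqref{star}, integrated in $t,x$, is continuous under strong convergence of $g_k$. Thus
\[
\|Y_k\|^2-\langle Y_k,\zeta\vartheta(g_k)w_k\rangle\to\|Y\|^2-\langle Y,\zeta\vartheta(g)w\rangle .
\]
By weak convergence, this means that $\|Y_k-Y\|^2=\langle Y_k-Y,\zeta\vartheta(g_k)w_k\rangle+o(1)$.
\end{proof}

If $\vartheta=1$ on the support of $\Theta$, then on the set $\{\zeta=1\}$
\begin{equation}\label{quad}
\Theta(g)\nabla_vg\cdot K=\Theta(g)\int Y(g)\cdot q\,dv_* .
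\end{equation}
Under \eqref{U}, this term is therefore bounded in $L^1$, locally in $v$. The same is true of $K$, because $\int_{|v|\le R}|K|\,dv\le C_R\sqrt{n\sigma}$.

\section{Existence of physical solutions}\label{S3}

We use the following averaging lemma. Part (a) is in \cite[Appendix 2]{MT}, and part (b) follows from \cite{PSo}. Mollification in $t,x$ reduces the case of measures to that of $L^1$ functions.

\begin{lem}\label{av}
Let $u_k$ be bounded in $L^\infty((0,T)\times\T^3\times\R^3)$ and satisfy $\e_k\partial_tu_k+v\cdot\nabla_xu_k=h_{0,k}+\nabla_v\cdot h_{1,k}$. Assume that $0<\e_k\le1$ and that $h_{0,k},h_{1,k}$ are bounded as measures, locally in $v$. Let $\psi\in C_c^\infty(\R^3)$.

\textbf{(a)} The averages $\int u_k\psi\,dv$ are equicontinuous in $L^1_{t,x}$ under translations in $x$.

\textbf{(b)} If $\e_k$ is constant, they are relatively compact in $L^1_{t,x}$.
\end{lem}

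\begin{prop}\label{exist}
Under \textup{(A1)} and \textup{(A2)}, there is a family of physical solutions of \eqref{sys}.
\end{prop}

\begin{proof}
Fix $\e$. The regularization has to preserve the \emph{local} momentum and entropy balances, so we do not mollify the collision operator in $x$.

\emph{Regularized system.} Replace $a$ by
\[
(1+n/k)^{-1}a_k,\qquad a_k(z)=\frac{|z|^2I_3-z\otimes z}{(|z|^2+k^{-2})^{3/2}} .
\]
Replace $G$ by $\rho_k*\rho_k*G$, where $\rho_k$ is a radial nonincreasing mollifier. Mollify $B$, and take the data $\min(f_s^\ini,k)\mathbf 1_{|v|\le k}$. Their energy and entropy converge by dominated convergence.

We solve this system on $[0,k]$ by a fixed point. Freeze the potential, and freeze the electron distribution in the coefficients of $Q$. These coefficients and their $v$-derivatives are bounded by a constant depending only on $k$, and the mass bounds the potential in $C^2_x$. The ion equation is solved by characteristics.

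The electron equation is then linear and uniformly elliptic in $v$. The variational method of \cite[Appendix A]{D86}, used in $L^2(M_{1,1}^{-1})$, gives a unique nonnegative weak solution with one $v$-derivative in this space. Since $\kappa>0$, the operator $\mathcal F$ dominates the lower-order terms at large velocities. For the same reason $Ce^{Ct-|v|^2/3}$ is a supersolution, with $C=C(k,\e)$. The solution map is continuous, by uniqueness, and compact: for $f$ this follows from Lemma \ref{av}(b) and the bound on $\nabla_vf$, and for $\phi$ from the continuity equations. Schauder's theorem gives a solution $(f_{i,k},f_k)$.

\emph{Uniform bounds.} The Gaussian bound and $\nabla_vf_k\in L^2$ justify the moment identities and the chain rule. Section \ref{S2} therefore applies, with the regularized field energy and dissipation. Only the electric terms in Proposition \ref{gain} need comment. Estimate \eqref{self} holds for $\rho_k*n$, and this suffices for \eqref{cross}. The kernel $U_k=\rho_k*\rho_k*U$ is radial and nonincreasing, and Newton's theorem gives $|z||\nabla U_k|\le U_k+C$. Hence $S$ is still nonnegative and bounded in $L^1_x$. So \eqref{U} holds uniformly in $k$ and $\e$.

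Lemma \ref{landau} also holds along the regularization. Indeed, $\nabla\cdot a_k=-2z(|z|^2+k^{-2})^{-3/2}$ has as divergence $-8\pi$ times an approximate identity, and $(1+n_k/k)^{-1}$ does not depend on $v$ and tends boundedly to $1$ in measure.

\emph{The limit $k\to\infty$.} Lemma \ref{av}(b) applies to $\beta(f_k)$. Since $\nabla_vf_k$ is bounded in $L^1$, the functions $\beta(f_k)$ are locally compact in $L^1$. By \eqref{U} and \eqref{Lp}, a subsequence of $f_k$ converges in $L^1$ to some $f$.

We may assume that $f_{i,k}$ converges weakly-$\star$. The ion field is compact by the $L^{5/3}$ bound on $n_{i,k}$ and the continuity equation. Thus $\nabla_x\phi_k$ converges strongly in $L^p$ for $p<2$, and 2) follows. By \eqref{dom}, the entropy and its flux converge in $L^1$, and so does $\omega f_k$. Lower semicontinuity then gives 1), 4) and 5).

In \eqref{ren}, every term passes to the limit except those containing $\Theta$. Choose $\zeta,\vartheta$ as in \eqref{quad} and use \eqref{star} with $\Xi=\Theta$. In the interior of $\{\zeta=1\}$, the defect $\mathfrak m_\beta^\e$ is the weak limit of
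\[
\Theta(g_k)\Big(\frac1\e\int|Y_k-Y|^2dv_*+\e\nu|\nabla_vg_k-\nabla_vg|^2\Big).
\]
It is nonnegative when $\beta$ is concave. Since $\|w_k\|_2\le C\e$, Lemma \ref{landau}(b) shows that its mass is $O(\e)$.
\end{proof}

\section{Strong compactness of the electron distribution}\label{S4}

Fix a family of physical solutions and a time $T$. Subsequences are not relabeled, and a diagonal argument covers all $T$. We often omit the superscript $\e$. From $g=[g]+\e r$ and $[r]=0$ we get
\[
\e^{-1}Lf=-2\nu gr+\e\nu(r^2+[r^2]).
\]
Moreover $(v\wedge B)\cdot\nabla_v\beta([g]^2)=0$, since $[g]$ is radial. Equation \eqref{ren} thus becomes
\begin{equation}\label{ren2}
\e\partial_t\beta(f)+v\cdot\nabla_x\beta(f)=h_0^\e+\nabla_v\cdot h_1^\e,
\end{equation}
with
\begin{align*}
h_0^\e&=-2\nu g\beta'(f)r+\Theta(g)\nabla_vg\cdot K+O(\e),\\
h_1^\e&=-\beta(f)\nabla_x\phi+(v\wedge B)\frac{\beta(g^2)-\beta([g]^2)}\e+2g\beta'(f)K+O(\e).
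\end{align*}
The $O(\e)$ terms are measured in total variation, locally in $v$. The magnetic term is bounded by $C|v||r|$. By \eqref{sig} and \eqref{quad}, both $h_0^\e$ and $h_1^\e$ are bounded as measures, locally in $v$.

\begin{lem}\label{nH}
The fluxes $j^\e,J^\e$ are bounded in $L^1_{t,x}$, and $n^\e,H^\e$ are relatively compact in $L^1_{t,x}$.
\end{lem}

\begin{proof}
Put $g_s=[g]+s(g-[g])$. Subtracting radial functions, we find
\begin{equation}\label{flux}
j^\e=2\int_0^1\!\!\int v\,r\,g_s\,dv\,ds,\qquad J^\e=2\int_0^1\!\!\int v\,r\,g_s\ln g_s^2\,dv\,ds .
\end{equation}
We have $g_s^2\le f+[f]$ and $|v|^2/\nu\le C\jv^{2-\kappa_1}$. The bounds on the fluxes follow from \eqref{sig}, \eqref{Lp} and \eqref{dom}.

Apply Lemma \ref{av}(a) to \eqref{ren2}. Since $\nabla_vf^\e$ is bounded in $L^1$, mollification in $v$ approximates $\beta(f^\e)$ uniformly. So $\beta(f^\e)$ itself is equicontinuous under $x$-translations, locally in $v$. By \eqref{U}, \eqref{Lp} and \eqref{dom}, the families $f^\e$ and $f^\e\ln f^\e$ are equi-integrable and tight. Hence $n^\e$ and $H^\e$ are equicontinuous in $L^1_{t,x}$ under $x$-translations.

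Testing 5) with a function of $t$ shows that the slack in this inequality has bounded mass on $(0,T)\times\T^3$. Thus $\partial_tn^\e$ and $\partial_tH^\e$ are sums of bounded measures and divergences of bounded $L^1$ fields. The spatial mollifications of $n^\e$ and $H^\e$ are then bounded in $BV_{t,x}$, which proves compactness.
\end{proof}

\begin{prop}\label{strong}
Along a subsequence, $f^\e\to M_{n,\theta}$ in $L^1$, for some measurable $n\ge0$ and $\theta>0$.
\end{prop}

\begin{proof}
The set $\mathcal K_R=\{f\ge0:m(f)+I(f)\le R\}$ is compact in $L^1_v$ and bounded in $L^3_v$. On it, the density and $H$ are continuous, and $\mathcal D$ is lower semicontinuous.

Suppose that $f=g^2\in\mathcal K_R$ and $\mathcal D(f)=0$. Then $g$ is radial, say $\nabla_vg=\gamma(|v|)v$. Since $\sqrt a\,v=\sqrt a\,v_*\ne0$ almost everywhere, $w(g)=0$ gives $g_*\gamma=g\gamma_*$. So $f$ is zero or a centered Maxwellian. Such a function is determined by its density and its entropy.

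By compactness, for each $R$ and $\eta>0$ there is therefore $\delta>0$ such that, for $f,\tilde f\in\mathcal K_R$,
\[
\Big|\int(f-\tilde f)\,dv\Big|+|H(f)-H(\tilde f)|+\mathcal D(f)+\mathcal D(\tilde f)\le\delta\quad\Longrightarrow\quad\|f-\tilde f\|_{L^1_v}\le\eta .
\]
Take a subsequence along which $n^\e$ and $H^\e$ converge in $L^1$. We have $\mathcal D(f^\e)=\e^2\sigma^\e\to0$ in $L^1$, and $f^\e(t,x,\cdot)\in\mathcal K_R$ outside a set of measure $C/R$. So $f^\e$ is Cauchy in measure as an $L^1_v$-valued function of $(t,x)$. As $n^\e$ is equi-integrable, $f^\e$ converges in $L^1$. By lower semicontinuity, the limit has $\mathcal D=0$ almost everywhere. We set $\theta=1$ where $n=0$.
\end{proof}

\section{Passing to the limit in equation \eqref{ren2}}\label{S5}

We begin with the linear problem \eqref{cellp}. The matrix $a*M_{n,\theta}$ has one eigenvalue comparable to $\jv^{-3}$, in the direction of $v$, and two comparable to $\jv^{-1}$ \cite{DLe}. The norms
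\[
\|h\|_V^2=\int\nu h^2+\int\nabla h\cdot(a*M_{n,\theta})\nabla h
\]
are therefore equivalent, locally uniformly in $(n,\theta)\in(0,\infty)^2$.

\begin{lem}\label{cell}
Let $h\in L^2(\nu\,dv)$, and define $\Lambda h$ as a distribution on $\{v\ne v_*\}$. Then $\Lambda h\in L^2$ if and only if $\|h\|_V<\infty$, and $\int\nu h^2+\|\Lambda h\|_2^2$ is comparable to $\|h\|_V^2$. Problem \eqref{cellp} has a unique solution. On compact sets of parameters, $\mathbb D$ is Lipschitz in $(n,\theta)$ and $X\cdot\mathbb DX\ge c|X|^2$.
\end{lem}

\begin{proof}
Up to terms of $L^2$ norm at most $C\|h\|_2$, $\Lambda h$ equals $w_0=\sqrt a\,(g_*\nabla_vh-g\nabla_{v_*}h_*)$. Hence $\|\Lambda h\|_2\le C\|h\|_V$.

Conversely, suppose that $w_0\in L^2$. For a nonzero $0\le\psi\in C_c^\infty$, multiply by $\sqrt a\,\psi_*$ and integrate in $v_*$:
\[
(a*(g\psi))\nabla h=\int\sqrt a\,\psi_*w_0\,dv_*+g\,\big(b*(\psi h)-a*(h\nabla\psi)\big).
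\]
At first this holds outside the support of $\psi$. The matrix on the left is smooth and positive definite, so varying $\psi$ shows that $h\in H^1_{\rm loc}$. The identity then holds almost everywhere, and we may let $\psi$ tend to $g$. Taking the scalar product with $\nabla h$ gives
\[
\big(\nabla h\cdot(a*g^2)\nabla h\big)^{1/2}\le\|w_0(v,\cdot)\|_2+C\jv^{3/2}g\,|b*(gh)-a*(h\nabla g)| .
\]
The convolutions are bounded in $L^2+L^\infty$ by $C\|h\|_2$. This proves the first assertion.

For $h=v\cdot k(|v|)$ we have $(v\wedge B)\cdot\nabla_vh=v\cdot(B\wedge k)$. The magnetic part of $\mathcal B$ is thus bounded and skew-symmetric on $V$, and the Lax--Milgram lemma applies. The right-hand side of \eqref{cellp} is an injective linear function of $X$, so $\|h_X\|_V\ge c|X|$. Finally, the squares of the derivatives of $g$ in $(n,\theta,v)$ are bounded by multiples of $M_{1,2\theta}$. Hence $\Lambda:V\to L^2$ depends smoothly on $(n,\theta)$, and so does $h_X$.
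\end{proof}

From now on $M=M_{n,\theta}$ is the limit in Proposition \ref{strong} and $g=\sqrt M$. By \eqref{sig}, we may assume that $r^\e\rightharpoonup r$ in $L^2(\nu)$ and $q^\e\rightharpoonup q$ in $L^2$. By \eqref{dom} and the remark after it, the factors multiplying $r^\e$ in \eqref{flux} converge strongly in $L^2(\nu^{-1})$. Therefore, weakly in $L^1_{t,x}$,
\begin{equation}\label{limflux}
j^\e\rightharpoonup2\int vgr\,dv,\qquad J^\e\rightharpoonup2\int vgr\ln M\,dv .
\end{equation}

Since $w(g^\e)=\e q^\e\to0$ in $L^2$, Lemma \ref{landau}(b) shows that $Y(g^\e)\to Y(g)$ \emph{strongly}. Also, $\zeta g^\e\beta'(f^\e)\sqrt a\,g^\e_*$ converges strongly in $L^2$, because $\int\zeta^2|v-v_*|^{-1}dv$ is bounded. Using \eqref{quad}, we can pass to the limit in every term of \eqref{ren2}:
\begin{multline}\label{lim}
v\cdot\nabla_x\beta(M)=-2\nu g\beta'(M)r+\Theta(g)\nabla_vg\cdot K\\
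+\nabla_v\cdot\Big(-\beta(M)\nabla_x\phi+2g\beta'(M)\big((v\wedge B)r+K\big)\Big).
\end{multline}
Here $K=\int\sqrt a\,g_*q\,dv_*$, and $\nabla_x\phi$ is the weak limit of $\nabla_x\phi^\e$.

\begin{lem}\label{sob}
One has $\Phi(n,\theta)\in L^1_tW^{1,1}_x$ for all $\Phi\in C_c^\infty((0,\infty)^2)$. If $\beta$ is admissible and $\psi\in C_c^\infty(\R^3\setminus\{0\})$ is radial, then $\int\beta(M)\psi\,dv\in L^1_tW^{1,1}_x$, and on $\{n>0\}$ its gradient is given by the chain rule.
\end{lem}

\begin{proof}
Testing \eqref{lim} with $3v\psi/|v|^2$ shows that $\nabla_x\int\beta(M)\psi\,dv\in L^1_{t,x}$.

Fix $z_0=(n_0,\theta_0)$. Use the coordinates $\xi=(\alpha,1/\theta)$, in which $\ln M=\alpha-|v|^2/(2\theta)$ is linear. Let $\psi_1,\psi_2$ be radial probability densities supported in the shells $1<|v|<2$ and $3<|v|<4$. Choose an admissible nondecreasing $\beta$ such that $\beta(s)-\ln s$ is constant whenever $\ln s$ is within distance $1$ of the values of $\ln M_{z_0}$ on $1\le|v|\le4$. Put $u(z)=(\int\beta(M_z)\psi_l\,dv)_{l=1,2}$.

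Near $z_0$, the map $u$ is an invertible affine function of $\xi$. For any $z$, the difference $\ln M_z-\ln M_{z_0}$ is affine in $|v|^2$. On at least one of the two shells, it has constant sign and modulus at least $c|\xi-\xi_0|$. Hence
\[
|u(z)-u(z_0)|\ge\min(1,c|\xi-\xi_0|),
\]
and the left-hand side is at least $1$ if $n=0$. Consequently, every smooth $\Phi$ supported close to $z_0$ is a smooth compactly supported function of $u$. A partition of unity proves the first claim. The chain rule follows from locality of weak derivatives.
\end{proof}

\begin{prop}\label{ident}
The limits in \eqref{limflux} are the fluxes $j,J$ of Definition \ref{D2}, and
\[
\sigma\le2\iint|q|^2dv\,dv_*+4\int\nu r^2dv .
\]
\end{prop}

\begin{proof}
Both claims are clear on $\{n=0\}$. We work on $\{n>0\}$.

\emph{Linearization by parity.} Use the subscripts $+$ and $-$ for even and odd parts under the reversal of all velocities. Since $[g^\e]$ is even, $g^\e_-=\e r^\e_-$. The odd part of $g^\e g^\e_*$ is therefore exactly $\e(g_+^\e r_{-*}^\e+r_-^\e g_{+*}^\e)$, and
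\[
q^\e_+=\sqrt a\,(\nabla_v-\nabla_{v_*})(g_+^\e r_{-*}^\e+r_-^\e g_{+*}^\e).
\]
As $g_+^\e\to g$ strongly in $L^2$, we obtain $q_+=\Lambda r_-$ away from the diagonal, for almost every $(t,x)$. By Lemma \ref{cell}, $\|r_-\|_V<\infty$.

\emph{The equation for $r$.} Test \eqref{lim} in $v$ with $u=v\cdot k(|v|)\in C_c^\infty(\R^3\setminus\{0\})$. By Lemma \ref{sob}, the result is an identity between $L^1_{t,x}$ functions. Let $u$ range over a countable dense family, and let $\beta$ range over a sequence with $\beta'=1$ on larger and larger intervals. At almost every $(t,x)$ we may then take $\beta'=1$ on the whole range of $M(t,x,\cdot)$.

Put $\tilde h=gu$. Since $w(g)=0$, we have $\Lambda\tilde h=\sqrt a\,gg_*(\nabla u-(\nabla u)_*)$. Moreover $q$ changes sign when $v$ and $v_*$ are exchanged, so $2\int gK\cdot\nabla u=\iint q\cdot\Lambda\tilde h$. With $X$ as in \eqref{ET}, the identity reads
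\[
2\int\nu r\tilde h+\iint q\cdot\Lambda\tilde h+2\int r(v\wedge B)\cdot\nabla_v\tilde h=-\int g\,v\cdot\big(X_0+\tfrac12|v|^2X_1\big)\tilde h .
\]
Since $\tilde h$ is odd and $\Lambda\tilde h$ is even, we may replace $r$ by $r_-$ and $q$ by $\Lambda r_-$. These test functions are dense in $V$, by truncation and radial mollification.

\emph{Projection.} Let $P$ be the projection on spherical harmonics of degree one. The forms $\int\nu h^2$ and $\|\Lambda h\|_2^2$ are invariant under rotations, so $P$ is orthogonal for both. The last identity says that $2Pr$ solves \eqref{cellp}. Hence $2Pr=h_X$.

The limits in \eqref{limflux} depend only on $Pr$, so they equal $j$ and $\alpha j-j_E/\theta=J$. Finally,
\[
\sigma=2\|\Lambda Pr\|_2^2+4\int\nu(Pr)^2\le2\|q_+\|_2^2+4\int\nu r^2,
\]
and $\|q_+\|_2\le\|q\|_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Existence is Proposition \ref{exist}. The convergence of $f^\e$ follows from Proposition \ref{strong} and \eqref{U}, and that of the fluxes from Proposition \ref{ident}. The ions and the field converge as in Section \ref{S3}. This gives 3) of Definition \ref{D2}, while 2) follows from Lemma \ref{sob} and Proposition \ref{ident}. A direct computation gives
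\[
\int\omega M\,dv=n\lambda(\theta),\qquad\int\nu|v|^2M\,dv=n\theta\lambda(\theta),\qquad I(M)=\frac{n\lambda(\theta)}\theta .
\]
The bounds 1) and the energy inequality follow by lower semicontinuity. In the entropy inequality, $H^\e$, $J^\e$ and $\int\omega f^\e dv$ converge. For any test function $\varphi\ge0$, we have $\liminf\iint\varphi(\sigma^\e+I(f^\e))\ge\iint\varphi(\sigma+I(M))$ by \eqref{sig} and Proposition \ref{ident}. Since $I(M)-\int\omega M\,dv=W/\theta$, this proves 4).
\end{proof}

\section{Stability of the limit}\label{S6}

We now prove Theorem \ref{T2}. Weighting the relative entropy by $\bar\theta$ removes the energy flux from the computation. This device is due to Dafermos \cite{Da} and Feireisl and Novotn\'y \cite{FN2}.

We write $\nabla=\nabla_x$, $z=(n,\theta)$, $\mu=\theta\alpha$, and $\delta u=u-\bar u$ for any quantity $u$. Set
\[
F=(j,J),\qquad\Gamma=(\nabla(\mu-\phi),-\nabla\theta).
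\]
On $\{n>0\}$ we have $\theta\sigma=-F\cdot\Gamma$ and $F=-\mathbb L(z,B)\Gamma$ for a matrix $\mathbb L$. By Lemma \ref{cell}, on compact sets $\mathbb L$ is Lipschitz in $z$ and $\Gamma\cdot\mathbb L\Gamma\ge c|\Gamma|^2$. The pressure $p=n\theta$ satisfies
\begin{equation}\label{GD}
dp=n\,d\mu-H\,d\theta .
\end{equation}
The electron part of $\mathcal E$ has density
\begin{equation}\label{hh}
\mathfrak h=\tfrac32n\theta+\bar\theta H-\bar\mu n+\bar p=\bar\theta\Big(n\ln\frac n{\bar n}-n+\bar n\Big)+\frac32n\Big(\theta-\bar\theta-\bar\theta\ln\frac\theta{\bar\theta}\Big).
\end{equation}

Let $\bar f_i$ be supported in $|v|\le R$, with $R\ge1$, and let $A=\|\nabla\bar\phi\|_\infty$. Take a smooth nondecreasing $\zeta_0$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define
\[
\chi(t,v)=\tfrac12|v|^2\zeta_0(|v|-R-At),\qquad\chi_0=\tfrac12|v|^2-\chi .
\]
Then $\chi_0$ is radial and compactly supported, and $\partial_t\chi+A|\nabla_v\chi|\le2A\chi$.

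\begin{lem}\label{rel}
For almost every $t$, $\ \mathcal E(t)\le\mathcal E^\ini+C\int_0^t\mathcal E+\int_0^t\int\mathcal R$, where
\[
\mathcal R=\Big(1-\frac{\bar\theta}\theta\Big)W-\bar\theta\sigma-F\cdot\bar\Gamma+\bar j\cdot\nabla\delta\phi+\partial_t\bar\theta\,\delta H-\partial_t\bar\mu\,\delta n .
\]
\end{lem}

\begin{proof}
All relations below are understood after integration from $0$ to $t$. The ion continuity equation holds, since $n_i\nabla\phi\in L^1$. The Poisson and continuity equations give
\[
\frac d{dt}\int\Big(\frac12|\nabla\bar\phi|^2-\nabla\phi\cdot\nabla\bar\phi\Big)=-\int\nabla\bar\phi\cdot(j_i-j)-\int\nabla\delta\phi\cdot(\bar j_i-\bar j).
\]
Add the energy inequality, and subtract the ion equation tested with $\chi_0$. Since $\bar j_i=\int\nabla_v\chi_0\,\bar f_i\,dv$, we get
\begin{multline*}
\frac d{dt}\Big(\int\tfrac32n\theta+\iint\chi f_i+\tfrac12\|\nabla\delta\phi\|_2^2\Big)\le\int(W+j\cdot\nabla\bar\phi+\bar j\cdot\nabla\delta\phi)\\
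+\iint(\partial_t\chi-\nabla\bar\phi\cdot\nabla_v\chi)f_i+\iint\nabla\delta\phi\cdot\nabla_v\chi_0\,\delta f_i .
\end{multline*}
The last line is at most $C\mathcal E$.

Next, test the ion equation with $\bar f_i$. As $\|f_i(t)\|_2\le\|f_i^\ini\|_2$ and $\|\bar f_i\|_2$ is constant,
\[
\frac d{dt}\frac12\|\delta f_i\|_2^2\le\iint\delta f_i\,\nabla\delta\phi\cdot\nabla_v\bar f_i\le C\mathcal E .
\]
Finally, test the entropy inequality with $\bar\theta$ and the continuity equation with $\bar\mu$. By \eqref{GD},
\[
\frac d{dt}\int(\bar\theta H-\bar\mu n+\bar p)\le\int\Big(\partial_t\bar\theta\,\delta H-\partial_t\bar\mu\,\delta n+J\cdot\nabla\bar\theta-j\cdot\nabla\bar\mu-\bar\theta\sigma-\frac{\bar\theta}\theta W\Big).
\]
The sum of the three inequalities is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Choose $\eta_0>0$ and $\Phi\in C_c^\infty((0,\infty)^2)$ equal to $1$ within distance $2\eta_0$ of the range of $\bar z$. The functions $u_1=\Phi(z)\delta\mu$ and $u_2=\Phi(z)\delta\theta$ belong to $L^\infty\cap L^1_tW^{1,1}_x$. We use them to test the continuity equation and \eqref{enteq} for the classical solution. This shows that $\mathcal R$ has the same integral as
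\[
\mathcal R'=\mathcal R+u_1\partial_t\bar n-\bar j\cdot\nabla u_1-u_2\big(\partial_t\bar H+\bar\sigma+\bar W/\bar\theta\big)+\bar J\cdot\nabla u_2 .
\]

\emph{Where $|\delta z|\le\eta_0$.} With $s=\theta/\bar\theta$, the terms combine into
\begin{align*}
\mathcal R'={}&\frac1s(F-s\bar F)\cdot(\Gamma-s\bar\Gamma)+\delta\theta\Big(\frac W\theta-\frac{\bar W}{\bar\theta}\Big)\\
&+\big(\partial_t\bar\theta\,\delta H-\partial_t\bar\mu\,\delta n+\delta\mu\,\partial_t\bar n-\delta\theta\,\partial_t\bar H\big).
\end{align*}
The second term is $O(|\delta z|^2)$. So is the third, by \eqref{GD} and the symmetry of the Hessian of $p$ in $(\mu,\theta)$. For the first, write
\[
F-s\bar F=-\mathbb L(\Gamma-s\bar\Gamma)-s(\mathbb L-\bar{\mathbb L})\bar\Gamma .
\]
The first term is then at most $-c|\Gamma-s\bar\Gamma|^2+C|\delta z||\Gamma-s\bar\Gamma|$. Hence $\mathcal R'\le C|\delta z|^2\le C\mathfrak h$.

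\emph{Where $|\delta z|>\eta_0$.} Here \eqref{hh} gives $1+n+n\theta+n|\ln n|+|H|\le C\mathfrak h$. On the support of $\Phi$ we have $|\nabla z|\le C(\sqrt\sigma+|\nabla\phi|)$. Also $(1-\bar\theta/\theta)W\le-cn/\theta+Cn$. Therefore
\[
\mathcal R'\le-c\sigma-c\frac n\theta+C|F|+C\big(\mathfrak h+|\nabla\delta\phi|^2\big).
\]
Since $F=\int(v,v\ln M)\,gh_X\,dv$ and $\int\nu h_X^2\le\sigma$,
\[
|F|^2\le C\sigma\,\Upsilon,\qquad\Upsilon=n(1+\theta)^{(1-\kappa/2)_+}(1+\ln^2n+\ln^2\theta).
\]
Under either hypothesis of the theorem, for every $\eta>0$,
\[
\Upsilon\le\eta\,\frac n\theta+C_\eta\big(1+n+n\theta+n\ln_+^2n\big).
\]
This is immediate if $\kappa\ge2$, or at points where $\theta$ is bounded. At points where $n$ is bounded and $\theta\ge1$, use $\theta^{1-\kappa/2}\ln^2n\le\theta+|\ln n|^{4/\kappa}$.

Young's inequality now gives $\mathcal R'\le C(\mathfrak h+|\nabla\delta\phi|^2+n\ln_+^2n)$. For any $\ell\ge1$, distinguishing whether $\ln n\le\ell$, we have
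\[
n\ln_+^2n\le C\ell\,\mathfrak h+Ce^{-\ell/8}n^{8/7}.
\]

\emph{Conclusion.} Integrate in $x$ and choose $\ell=8\ln(e+1/\mathcal E)$ at each time, letting $\ell\to\infty$ if $\mathcal E=0$. Lemma \ref{rel} yields
\[
\mathcal E(t)\le\mathcal E^\ini+C\int_0^t\Big(1+\int n^{8/7}dx\Big)\,\mathcal E\ln\Big(e+\frac1{\mathcal E}\Big)\,ds .
\]
The first factor is integrable in time, so Osgood's lemma gives the stated estimate. If $\mathcal E^\ini=0$, then $\mathcal E=0$. For $\kappa\ge2$, all limit points in Theorem \ref{T1} thus coincide with the classical solution, and the whole family converges.
\end{proof}

\end{document}
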